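# Roche-Lobe-Filling Binary Star Solutions of the Euler–Poisson Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct rigidly rotating two-star solutions of the isentropic Euler–Poisson equations in which a star fills its Roche lobe, so that its surface has a conical tip at the inner Lagrange point. They exist for every mass ratio when the adiabatic exponent $\gamma>6/5$ is close enough to $6/5$. For equal masses the two stars touch. For Roche's classical tidal model we cover the whole range $6/5<\gamma\le2$, and show that a connected family of equilibria joins the spherical star to a lobe-filling one. Both results come from a fixed-point map that builds the singular point into the solution.

## 1. Introduction

This paper concerns rigidly rotating solutions of the Euler–Poisson equations in $\mathbb R^3$:
$$\rho_t+\operatorname{div}(\rho v)=0,\qquad \rho(v_t+v\cdot\nabla v)+\nabla P(\rho)=\rho\nabla V[\rho],\qquad V[\rho]=\frac1{4\pi|x|}*\rho. \tag{1.1}$$
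The main example of a pressure law is the polytrope $P=K\rho^\gamma$. A gas turning rigidly about the $x_3$-axis with angular velocity $\omega$ solves (1.1) if its profile satisfies
$$\nabla P(\rho)=\rho\nabla\Phi,\qquad \Phi=V[\rho]+\tfrac12\omega^2(x_1^2+x_2^2). \tag{1.2}$$
A *star* is a component of $\{\rho>0\}$. It is bounded by a level surface of the effective potential $\Phi$.

In a binary system, $\Phi$ has a saddle between the stars, the inner Lagrange point. The level surface through it bounds the two *Roche lobes*. A star that fills its lobe is at the threshold of mass transfer, and the theory of close binaries is built on such configurations. They are usually described by Roche's model, which computes $\Phi$ as if both stars were point masses. For self-gravitating gas there are the formal expansions of Jeans [16] and Chandrasekhar [7], and many numerical computations, for example [11, 23].

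Rigorous constructions of binaries go back to Lichtenstein [19]. McCann [20] obtained gaseous binaries with large angular momentum as local energy minimizers, and Jang–Seok [15] studied their profiles, uniqueness and stability. Campos–del Pino–Dolbeault [6] glued widely separated components, and Chen [10] recently treated star–planet systems. In these works the bodies are small compared with their distance. We know of no rigorous construction of a binary in which a star reaches its Lagrange point. Our first result provides one.

**Theorem 1.1.** *Let $M_1\ge M_2>0$. There is $\gamma_0>6/5$, depending only on $M_1/M_2$, with the following property. For all $K>0$ and $6/5<\gamma<\gamma_0$, equation (1.2) with $P=K\rho^\gamma$ has a solution consisting of exactly two stars, of masses $M_1$ and $M_2$, and the first star fills its Roche lobe. If $M_1=M_2$, the stars touch at a common conical tip. If $M_1>M_2$, the second star is detached.*

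The dichotomy between equal and unequal masses agrees with Kuiper's heuristic argument [17].

In the classical *Roche problem* [9], one keeps the self-gravity of one star and replaces the potential of the companion by its quadratic Taylor polynomial. This gives
$$\nabla P(\rho)=\rho\nabla\Phi,\qquad \Phi=V[\rho]+\lambda Q,\qquad Q=\tfrac12(x_1^2+k_2x_2^2+k_3x_3^2),\quad k_3\le k_2<1. \tag{1.3}$$
For mass ratio $p\geq 0$ one has $(k_2,k_3)=(p,-1)/(3+p)$. Jeans's tidal problem is the case $k_2=k_3=-1/2$. A homogeneous liquid has explicit ellipsoidal solutions. For a gas, we reach the lobe-filling state without any small parameter.

**Theorem 1.2.** *Let $6/5<\gamma\le2$ and fix the central density. A compact connected set of solutions of (1.3) joins the spherical star, at $\lambda=0$, to a star that fills its Roche lobe.*

Detailed versions are Theorems 2.3 and 2.4. The latter also covers white dwarfs and King's model of star clusters.

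Our approach comes from the construction of a contiguous vortex-patch dipole by Huang and Tong [13]; see also [14]. They prescribe the singular point of the free boundary and choose the speed so that it is a stagnation point. They then take the level set through that point as the new boundary. Monotonicity and barriers control the resulting map, and a fixed point has the desired singularity by construction.

Here $\Phi$ replaces the stream function. For Theorem 1.1, three stagnation conditions determine the angular velocity, the axis and the surface level. We trap the densities under barriers that no fixed point can touch, and we compute a degree. The asymptotics behind the barriers are those of nearly critical elliptic equations [1, 22]. For Theorem 1.2, the controlling structure is convexity in $x_1^2$, which the Newtonian potential preserves. Normalizing an iteration by prescribed surface points is also the basis of Hachisu's numerical scheme [11].

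Our $\gamma_0$ is not explicit. For exponents such as $5/3$ we treat only the tidal model, and the exact two-body problem remains open. We do not address uniqueness or stability.

Section 2 states the results in full. Section 3 defines the map for the binary problem. Sections 4 and 5 prove the existence of a fixed point and describe its shape. Section 6 treats the tidal problem. Two auxiliary lemmas are proved in the appendices.

## 2. Lobe-filling equilibria

### 2.1. Reformulation of the problem

Write $e=(1,0,0)$. We call $M(\rho)=\frac1{4\pi}\int\rho$ the mass, so that $V[\rho]\sim M(\rho)/|x|$ at infinity.

Let $f$ be the inverse of the enthalpy $\rho\mapsto\int_0^\rho P'(t)t^{-1}dt$, extended by zero to negative arguments. For a polytrope,
$$f(u)=\mu u_+^n,\qquad n=\frac1{\gamma-1},\qquad \mu=((n+1)K)^{-n}.$$
Since $P(f(u))=\int_0^uf$, the following holds for any ball $\Omega$ and any $u\in C^1(\overline\Omega)$:
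$$u\le0\text{ on }\partial\Omega,\quad \rho=f(u)\mathbf 1_\Omega\quad\Longrightarrow\quad P(\rho)\in C^1(\mathbb R^3),\quad\nabla P(\rho)=\rho\nabla u. \tag{2.1}$$
We seek each star in this form, with $u-\Phi$ constant.

**Definition 2.1.** A star $D$ *fills its Roche lobe at* $L\in\partial D$ if

- $\nabla\Phi(L)=0$ and $\nabla^2\Phi(L)=\operatorname{diag}(A_1,-A_2,-A_3)$ with all $A_j>0$;
- near $L$, $D$ coincides with one of the two sets $\{\Phi>\Phi(L),\ \pm(x-L)_1>0\}$.

By Taylor's formula, $\partial D$ is then tangent at $L$ to one half of the cone $A_1y_1^2=A_2y_2^2+A_3y_3^2$.

### 2.2. The Roche potential

Let $M_1\ge M_2>0$ and $M_1+M_2=1$. Put $a_1=0$, $a_2=e$, $r_i=|x-a_i|$ and $\varphi(r)=1/r+r^2/2$. The effective potential of two point masses is
$$\Phi_0=\frac{M_1}{r_1}+\frac{M_2}{r_2}+\frac{x_1^2+x_2^2}2-M_2x_1+\frac{M_2}2=M_1\varphi(r_1)+M_2\varphi(r_2)-\frac{x_3^2}2 .$$
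It is strictly convex on the segment $(a_1,a_2)$ and has one critical point $L_0$ there. Let $d_i=|L_0-a_i|$ and $C_0=\Phi_0(L_0)$. Since $\varphi\ge\varphi(1)=3/2$, we have $C_0>3/2$. Moreover,
$$\nabla^2\Phi_0(L_0)=\operatorname{diag}(1+2b_0,\,1-b_0,\,-b_0),\qquad b_0=M_1d_1^{-3}+M_2d_2^{-3}>1. \tag{2.2}$$

**Lemma 2.2.** *Let $x\ne L_0$. If $0<r_i\le d_i$, then $(x-a_i)\cdot\nabla\Phi_0<0$. If $r_i=d_i$, then $\Phi_0<C_0$.*

*Proof.* Take $i=1$; the other case is the same. With $r=r_1$ we have $1-r\le r_2\le1+r$. Since $\varphi'(1)=0$ and $\varphi''$ is positive and decreasing,
$$\varphi(r_2)\le\varphi(1-r),\qquad|\varphi'(r_2)|\le-\varphi'(1-r),$$
with equality only if $r_2=1-r$. The first inequality gives the second claim. The second inequality gives $\partial_r\Phi_0\le M_1\varphi'(r)-M_2\varphi'(1-r)\le0$, with equality throughout only at $L_0$. ∎

### 2.3. Main results

**Theorem 2.3.** *There is $n_0<5$, depending on $M_1$, such that for each $n\in(n_0,5)$ there exist $K,\omega>0$ and nonnegative $\rho_1,\rho_2\in C^1_c(\mathbb R^3)$ with $M(\rho_i)=M_i$ and the following properties.*

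1. *The sets $D_i=\{\rho_i>0\}$ are disjoint, and $D_i$ is star-shaped about $a_i$. After a translation in $x_1$, the density $\rho_1+\rho_2$ solves (1.2) with $P=K\rho^{1+1/n}$.*
2. *$D_1$ fills its Roche lobe at a point $L$ of the segment $(a_1,a_2)$. Away from $L$, both boundaries are $C^2$ surfaces on which $\nabla\Phi\neq0$.*
3. *If $M_1=M_2$, then $D_2$ is the mirror image of $D_1$ and $\overline D_1\cap\overline D_2=\{L\}$. Otherwise the closures are disjoint.*
4. *As $n\to5$, we have $\omega\to1$, $L\to L_0$ and $\nabla^2\Phi(L)\to\nabla^2\Phi_0(L_0)$. In Hausdorff distance,*
$$\overline D_i\to\{r_i\le d_i,\ \Phi_0\ge C_0M_1/M_i\}.$$

The last statement derives Roche's model as a limit of exact solutions. The scaling $\rho\mapsto a\rho(b\,\cdot)$ multiplies $K$ by $a^{2-\gamma}b^{-2}$ and the masses by $ab^{-3}$. These factors are independent when $\gamma\ne4/3$, so Theorem 1.1 follows.

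For (1.3), we fix a central enthalpy $\alpha>0$ and make two assumptions.

**(H1)** $f$ is convex on $\mathbb R$, zero on $(-\infty,0]$, and positive and $C^1$ on $(0,\infty)$.

**(H2)** The radial solution $U_\alpha$ of $-\Delta U=f(U)$, $U(0)=\alpha$, has a zero. That is, the spherical star has finite radius.

For polytropes, these hold exactly when $6/5<\gamma\le2$ [8].

Condition (H2) also holds whenever $f(u)\ge cu^p$ on $[0,\alpha]$ with $1\le p<3$. Indeed, a positive $U_\alpha$ would satisfy both $U_\alpha\ge c'/r$ for large $r$ and $U_\alpha\ge r^2f(U_\alpha)/3$, which is impossible. Hence white dwarfs, with $f=c(u^2+2c'u)^{3/2}$ for $u>0$, are included. So is King's law $f(u)=c\int_{\mathbb R^3}(\exp(u-|v|^2/2)-1)_+dv$, whose tidal models were computed in [3, 12].

**Theorem 2.4.** *Assume (H1) and (H2). There is a compact connected set of triples $(\rho,\lambda,R)\in C_0(\mathbb R^3)\times[0,\infty)\times(0,\infty)$ with the following properties.*

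1. *$\rho$ solves (1.3), is even in each variable, and satisfies $\rho(0)=f(\alpha)$. The set $D=\{\rho>0\}\subset B_R$ is star-shaped, and $\pm Re\in\partial D$.*
2. *The ratio $s=\lambda R/|\partial_1V[\rho](Re)|$ of tidal force to self-gravity at $Re$ has range $[0,1]$.*
3. *If $s=0$, then $\rho=f(U_\alpha)$. If $s<1$, then $\partial D$ is $C^2$. If $s=1$, then $D$ fills its Roche lobe at $\pm Re$, and $\partial D$ is $C^2$ elsewhere.*

## 3. A fixed-point formulation

In Sections 3–5 we take $9/2\le n<5$, and all constants may depend on $M_1$. We shall choose a constant $A$, then a constant $A'$, then a small $\delta$, and finally $n$ close to $5$. Constants $C_A$ may depend on $A$, but not on $A'$, $\delta$ or $n$.

### 3.1. Function sets

Let $\mathbb X$ be the affine Banach space of pairs $\rho=(\rho_1,\rho_2)$ of $C^1$ functions that are even in $x_2$ and $x_3$, with $\rho_i=0$ for $r_i\ge1$ and $M(\rho_i)=M_i$. Put
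$$V_i=V[\rho_i],\qquad\sigma_i=M_i/V_i(a_i),\qquad\langle r_i\rangle=(\sigma_i^2+r_i^2)^{1/2}.$$
The number $\sigma_i$ measures the radius of the core. Let $\mathbb M\subset\mathbb X$ be defined by the conditions
$$0<\sigma_i\le\delta,\qquad|\partial_1V_i(a_i)|\le\delta, \tag{3.1}$$
$$|\rho_i|\le AM_i\sigma_i^{n-3}\langle r_i\rangle^{-n},\qquad|\nabla\rho_i|\le A'M_i\sigma_i^{n-3}\langle r_i\rangle^{-n-1}, \tag{3.2}$$
for $i=1,2$. Let $\mathbb D$ be the subset where all these inequalities are strict and $\sigma_i>(5-n)^2$. Then $\mathbb D$ is open and bounded in $\mathbb X$, and $\overline{\mathbb D}\subset\mathbb M$.

**Lemma 3.1.** *For $\rho\in\mathbb M$,*
$$\int r_i|\rho_i|\le C_A\sigma_i,\qquad|V_i|\le C_A\langle r_i\rangle^{-1},\qquad|\nabla V_i|\le C_A\langle r_i\rangle^{-2}.$$
*For fixed $A,A'$, we have $V_i\to M_i/r_i$ in $C^2_{\rm loc}(\mathbb R^3\setminus\{a_i\})$ as $\sigma_i\to0$, uniformly in $\rho$ and $n$.*

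*Proof.* The function
$$\rho^\sharp(y)=\sigma_i^3M_i^{-1}\rho_i(a_i+\sigma_iy) \tag{3.3}$$
is bounded in modulus by $A(1+|y|^2)^{-9/4}$. Integrating this majorant against $|y|$, $|y-z|^{-1}$ and $|y-z|^{-2}$ gives the three bounds.

For the last claim, split $\rho_i$ with a fixed cutoff supported in a small ball about $a_i$. The outer part is $O(\sigma_i^{3/2})$ in $C^1$, so its potential tends to zero in $C^2$. The inner part has mass $M_i+o(1)$ and first absolute moment $O(\sigma_i)$. Away from that ball, its potential therefore converges smoothly to $M_i/r_i$. ∎

### 3.2. The nonlinear map

Given $\rho\in\mathbb M$, define
$$\Phi=V_1+V_2+\tfrac12\omega^2(x_1^2+x_2^2)-\beta x_1+\tfrac12M_2,$$
where
$$\beta=\partial_1(V_1+V_2)(a_1),\qquad \omega^2=\beta-\partial_1(V_1+V_2)(a_2).$$
This choice makes $a_1$ and $a_2$ critical points of $\Phi$. By Lemma 3.1 and (3.1), as $\delta\to0$,
$$(\omega^2,\beta)\to(1,M_2),\qquad\Phi\to\Phi_0\ \text{ in }C^2_{\rm loc}(\mathbb R^3\setminus\{a_1,a_2\}). \tag{3.4}$$
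Up to a constant, $\Phi$ is the effective potential for rotation about the vertical axis through $(\beta/\omega^2)e$.

For small $\delta$, (2.2) shows that $\Phi$ has a unique critical point $L$ on the $x_1$-axis near $L_0$. This point depends continuously on $\rho$, and $\nabla^2\Phi(L)$ is diagonal by evenness. Let $\Omega_i$ be the open ball centered at $a_i$ with $L\in\partial\Omega_i$. The two balls are disjoint.

We introduce two parameters, $\tau\in[0,1]$ and $c\in[0,c^*]$, where $c^*=C_0M_1/M_2$. With $c_1=0$ and $c_2=c$, set
$$u_i=\tau\big(\Phi-\Phi(L)-c_i\big)+(1-\tau)\Big(V_i-\partial_1V_i(a_i)\,(x-a_i)_1-\frac{2M_i}{d_i}\Big),\qquad H_i=u_i-V_i .$$
The binary problem corresponds to $\tau=1$, while at $\tau=0$ the stars do not interact. The parameter $c$ will be used to give both stars the same pressure law. Note that $\nabla u_i(a_i)=0$.

**Lemma 3.2.** *There is $C_1$, independent of $A$, $A'$ and $n$, such that for small $\delta$ and all $\rho\in\mathbb M$,*
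$$\|H_i\|_{C^2(\overline\Omega_i)}\le C_1,\qquad H_i(a_i)\le-1/C_1,\qquad u_i<0\ \text{ on }\partial\Omega_i\setminus\{L\}.$$

*Proof.* The first bound follows from Lemma 3.1 and (3.4). They also give, as $\delta\to0$,
$$H_i(a_i)=-\tau\big(C_0+c_i-\tfrac32M_{3-i}\big)-(1-\tau)\frac{2M_i}{d_i}+o(1), \tag{3.5}$$
which proves the second bound.

On $\partial\Omega_i$, the bracket multiplying $1-\tau$ in $u_i$ equals $-M_i/d_i+o(1)$. It remains to show that $\Phi<\Phi(L)$ on $\partial\Omega_i\setminus\{L\}$. On this sphere $y=x-L$ satisfies $y_1=O(|y|^2)$. In a small fixed neighborhood of $L_0$, the claim thus follows from Taylor's formula, (2.2) and (3.4). Outside that neighborhood it follows from Lemma 2.2 and (3.4). ∎

We now define
$$\mathbf T_{\tau,c}(\rho)=\big(\mu_1(u_1)_+^n\mathbf 1_{\Omega_1},\ \mu_2(u_2)_+^n\mathbf 1_{\Omega_2}\big),$$
where $\mu_i>0$ is chosen so that the $i$-th component has mass $M_i$. For small $\delta$ we have $u_i\ge V_i-C_1\ge1$ on a fixed small spherical shell about $a_i$. Hence $\mu_i$ is well defined and bounded.

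Each component vanishes on $\partial\Omega_i$ together with its gradient. For fixed $n$, the functions $u_i$ are bounded in $C^{1,1/2}(\overline\Omega_i)$ as $\rho$ ranges over $\overline{\mathbb D}$. Therefore $\mathbf T:\overline{\mathbb D}\times[0,1]\times[0,c^*]\to\mathbb X$ is continuous and has relatively compact image.

## 4. Existence of a fixed point

### 4.1. Fixed points do not touch the barriers

**Proposition 4.1.** *Fix $A,A'$ and a sufficiently small $\delta$. As $n\to5$, the following limits hold uniformly over $\tau$, $c$ and all fixed points $\rho\in\mathbb M$ of $\mathbf T_{\tau,c}$:*
$$\frac{\sigma_i|H_i(a_i)|}{(5-n)M_i}\to\frac\pi{32},\qquad\mu_iM_i^{n-1}\sigma_i^{3-n}\to3,\qquad\big\|\langle r_i\rangle V_i-M_i\big\|_{L^\infty}\to0,\qquad\partial_1V_i(a_i)\to0 .$$

*Proof.* We drop the index $i$. By (2.1), the compactly supported function $P=\rho u/(n+1)$ satisfies $\nabla P=\rho\nabla(V+H)$. The symmetry of the Newtonian kernel gives
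$$\int\rho\nabla V=0,\qquad \int\rho\,(x-a)\cdot\nabla V=-\frac12\int\rho V.$$
Integrating $\nabla P$, we get $\int\rho\,\partial_1H=0$. Lemmas 3.1 and 3.2 then give
$$|\partial_1V(a)|=|\partial_1H(a)|\le C_A\sigma. \tag{4.1}$$
Integrating $(x-a)\cdot\nabla P$, we get
$$(5-n)\int\rho V=-\int\rho\big(6H+2(n+1)(x-a)\cdot\nabla H\big)=24\pi M|H(a)|+O(C_A\sigma). \tag{4.2}$$
For small $\delta$, the right side is bounded below by a positive constant. Since $\int\rho V\le C_A/\sigma$, we obtain $\sigma\le C_A(5-n)\to0$. Together with (4.1), this proves the last limit.

Now take any sequence of fixed points with $n\to5$. Define $\rho^\sharp$ by (3.3), and put $V^\sharp=V[\rho^\sharp]$ and $\mu^\sharp=\mu M^{n-1}\sigma^{3-n}$. Then
$$M(\rho^\sharp)=1,\qquad V^\sharp(0)=1,\qquad\nabla V^\sharp(0)\to0.$$
On balls exhausting $\mathbb R^3$ we have $\rho^\sharp=\mu^\sharp(V^\sharp+O(\sigma))_+^n$. Evaluating at $y=0$ shows that $\mu^\sharp$ is bounded.

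By (3.2), along a subsequence $\mu^\sharp\to\mu_\infty$ and
$$\sup_y\,(1+|y|)^4|\rho^\sharp-\rho_\infty|\to0.$$
Consequently $M(\rho_\infty)=1$ and $\sup_y(1+|y|)|V^\sharp-V_\infty|\to0$, where $V_\infty=V[\rho_\infty]$. The limit is positive and solves $-\Delta V_\infty=\mu_\infty V_\infty^5$, with $\mu_\infty>0$.

By Caffarelli–Gidas–Spruck [5], every positive $C^2$ solution of this equation on $\mathbb R^3$ has the form $k(l^2+|y-y_0|^2)^{-1/2}$. Our three normalizations force $V_\infty=(1+|y|^2)^{-1/2}$ and $\mu_\infty=3$. This proves the second and third limits. Finally,
$$\frac\sigma{M^2}\int\rho V\to\int3(1+|y|^2)^{-3}dy=\frac{3\pi^2}4,$$
and (4.2) gives the first limit. ∎

**Corollary 4.2.** *One can choose $A$, then any large $A'$, and then $\delta$, so that for $n$ close to $5$ no map $\mathbf T_{\tau,c}$ has a fixed point in $\mathbb M\setminus\mathbb D$.*

*Proof.* Let $\rho\in\mathbb M$ be a fixed point, with $n$ close to $5$. By Proposition 4.1 and Lemma 3.2, $\sigma_i$ is comparable to $5-n$. So the inequalities (3.1) are strict and $\sigma_i>(5-n)^2$.

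On $\Omega_i$ we have $\langle r_i\rangle\le2$. With $C_2=2+2C_1/M_2$, it follows that
$$u_i\le C_2M_i\langle r_i\rangle^{-1},\qquad|\nabla u_i|\le C_A\langle r_i\rangle^{-2},\qquad\mu_i\le4M_i^{1-n}\sigma_i^{n-3}.$$
Therefore
$$\rho_i\le4C_2^5M_i\sigma_i^{n-3}\langle r_i\rangle^{-n},\qquad|\nabla\rho_i|\le C_AM_i\sigma_i^{n-3}\langle r_i\rangle^{-n-1}.$$
The constant $C_2$ does not depend on $A$, and $C_A$ does not depend on $A'$. We take $A=5C_2^5$ and $A'>C_A$. ∎

### 4.2. The degree

Let $\theta$ be the Lane–Emden function, that is, the radial solution of $-\Delta\theta=\theta_+^n$ with $\theta(0)=1$. Let $\xi_n$ be its zero. The following facts are essentially classical. We prove them in Appendix A.

**Lemma 4.3.** *Let $\rho=\theta_+^n$, $M=M(\rho)$ and $\sigma=M/V[\rho](0)$.*

1. *As $n\to5$, $\sigma/\xi_n\to0$. For $n$ close to $5$, $\rho$ satisfies the bounds (3.2), centered at the origin, with $4$ in place of $A$ and an absolute constant in place of $A'$.*
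2. *Suppose $\eta\in C^1_c$ is even in $x_2$ and $x_3$, has $\int\eta=0$, and satisfies, for some $t\in\mathbb R$,*
$$\eta=n\theta_+^{n-1}\big(V[\eta]-\partial_1V[\eta](0)\,x_1\big)+t\rho .$$
*Then $\eta=0$.*

We fix $A,A',\delta$ as in Corollary 4.2, with $A'$ larger than the absolute constant above.

**Proposition 4.4.** *For $n$ close to $5$, the Leray–Schauder degree of $I-\mathbf T_{\tau,c}$ on $\mathbb D$ is $\pm1$ for all $\tau$ and $c$.*

*Proof.* By Corollary 4.2 and homotopy invariance, we may take $\tau=0$. Then $\partial_1H_i$ is constant. At a fixed point we have $\int\rho_i\partial_1H_i=0$, so $\nabla V_i(a_i)=0$ and $u_i=V_i-2M_i/d_i$. By the maximum principle, $u_i<0$ outside $\Omega_i$. Thus
$$-\Delta V_i=\mu_i(V_i-2M_i/d_i)_+^n\quad\text{in }\mathbb R^3 .$$

We apply the theorem of Li–Ni [18]: if $g\in C^1$ and $g'\le0$ near $0$, then a positive solution of $-\Delta V=g(V)$ tending to zero at infinity is radial about some point, with negative radial derivative away from that point. Here the center must be $a_i$. Since $V_i=M_i/r_i$ outside the support, the radius of the support is $d_i/2$. So $\rho_i$ is the multiple of $\theta_+^n(2\xi_nr_i/d_i)$ that has mass $M_i$.

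Conversely, this pair lies in $\mathbb M$ by Lemma 4.3(1), because (3.2) is scale invariant. It is a fixed point, so it lies in $\mathbb D$ by Corollary 4.2.

Near this pair, $u_i$ is negative in a neighborhood of $\partial\Omega_i$. Hence $\mathbf T_{0,c}$ is differentiable there and acts on each component separately. After rescaling, Lemma 4.3(2) says that $1$ is not an eigenvalue of its derivative. The unique fixed point therefore has index $\pm1$. ∎

### 4.3. Matching the pressure laws

**Theorem 4.5.** *For $n$ close to $5$, there are $c\in[0,c^*]$ and a fixed point of $\mathbf T_{1,c}$ in $\mathbb D$ with $\mu_1=\mu_2$. As $n\to5$, $c\to C_0(M_1/M_2-1)$. If $M_1=M_2$, one can take $c=0$ and $\rho_2(x)=\rho_1(1-x_1,x_2,x_3)$.*

*Proof.* Let $M_1=M_2$. The maps $\mathbf T_{\tau,0}$ preserve the closed affine subspace of mirror-symmetric pairs. The proof of Proposition 4.4 applies in that subspace and yields a symmetric fixed point. By symmetry, $\mu_1=\mu_2$.

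Let $M_1>M_2$. The degree is nonzero, and there are no fixed points on $\partial\mathbb D$. By the Leray–Schauder continuation principle, there is a connected set of pairs $(\rho,c)$ with $\rho=\mathbf T_{1,c}(\rho)$ that meets both $c=0$ and $c=c^*$.

By Proposition 4.1, $\sigma_i$ and $\partial_1V_i(a_i)$ tend to zero on this set as $n\to5$. So (3.4) and (3.5) hold in this limit. Proposition 4.1 then gives, uniformly in $c$,
$$\sqrt{\frac{\mu_1}{\mu_2}}=\frac{\sigma_1M_2^2}{\sigma_2M_1^2}+o(1)=\frac{M_2|H_2(a_2)|}{M_1|H_1(a_1)|}+o(1)=\frac{M_2(C_0+c)-\frac32M_1M_2}{M_1C_0-\frac32M_1M_2}+o(1).$$
The last fraction is less than $1$ at $c=0$ and greater than $1$ at $c=c^*$. Hence $\mu_1=\mu_2$ somewhere on the connected set, and at such a point $M_2(C_0+c)=M_1C_0+o(1)$. ∎

## 5. Regularity of a fixed point

*Proof of Theorem 2.3.* Take the fixed point from Theorem 4.5. The balls $\Omega_i$ are disjoint, each $u_i-\Phi$ is constant, and $\mu_1=\mu_2$. By (2.1), $\rho_1+\rho_2$ solves $\nabla P(\rho)=\rho\nabla\Phi$ with $K=\mu_1^{-1/n}/(n+1)$. Also $\Phi\in C^2$, and (3.4) holds as $n\to5$.

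We claim that, for $n$ close to $5$,
$$(x-a_i)\cdot\nabla\Phi<0\quad\text{at every zero of }u_i\text{ in }\overline\Omega_i\setminus\{L\}. \tag{5.1}$$
A small fixed ball about $a_i$ contains no zeros, since $u_i\ge M_i/(2\langle r_i\rangle)-C_1$.

Given $\epsilon>0$, choose a small fixed neighborhood of $L_0$ in which $\nabla^2\Phi$ is within $\epsilon$ of the matrix (2.2). Write $y=x-L$. In this neighborhood, $\Phi(x)\ge\Phi(L)$ implies $|y|\le C|y_1|$. In $\overline\Omega_1\setminus\{L\}$ we have $y_1<0$, and in $\overline\Omega_2\setminus\{L\}$ we have $y_1>0$. So at a zero of $u_i$ in this neighborhood,
$$\frac{x-a_i}{r_i}\cdot\nabla\Phi=-(1+2b_0)|y_1|+O(\epsilon|y|+|y|^2)<0.$$
In the remaining region, (5.1) follows from Lemma 2.2 and (3.4).

By (5.1), $u_i$ cannot return to positive values along a ray from $a_i$ within $\Omega_i$. Thus $D_i$ is star-shaped. Since $u_i<0$ on $\partial\Omega_i\setminus\{L\}$, the set $\partial D_i\setminus\{L\}$ lies in $\Omega_i$. It is a $C^2$ surface by (5.1) and the implicit function theorem.

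Near $L$, the bound $|y|\le C|y_1|$ shows that $\{\Phi>\Phi(L),\,y_1<0\}$ lies in $\Omega_1$. This set therefore coincides there with $D_1$, so $D_1$ fills its Roche lobe at $L$.

If $M_1=M_2$, then $D_2$ is the mirror image of $D_1$. If $M_1>M_2$, then $u_2(L)=-c<0$, and $\overline D_2\subset\Omega_2$.

The limits in statement 4 follow from (3.4), the limit of $c$, and the strict radial monotonicity in Lemma 2.2. ∎

## 6. The tidal problem

We now assume (H1) and (H2). Let $B$ be the open unit ball. This time we fix the tip at $e$, and the stagnation condition determines $\lambda$.

### 6.1. An invariant cone

A continuous function $w$ that is even in each variable can be written as $w(x)=\hat w(x_1^2,x_2^2,x_3^2)$, with $\hat w=\hat w(t)$ defined on $[0,\infty)^3$. We call $w$ *admissible* if

**(a)** $\hat w$ is convex in $t_1$;

**(b)** $\hat w$ is nondecreasing in the directions $(1,-1,0)$ and $(0,1,-1)$.

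For example, $Q$ is admissible. By (b), an admissible function satisfies $w(x)\le w(|x|e)$. If it is also bounded above, then it is nonincreasing in $|x_1|$ by (a), and hence in $|x_2|$ and $|x_3|$ by (b).

Let $\mathbb K$ be the cone of nonnegative admissible functions vanishing outside $B$. Set $\kappa=3/256$ and $Z_j=x_j^{-1}\partial_j=2\partial_{t_j}$. The next proof raises the dimension, a device familiar from the theory of vortex rings [21].

**Lemma 6.1.** *If $\rho\in\mathbb K$, then $V=V[\rho]$ is admissible. Moreover, $\hat V-\kappa M(\rho)t_1^2$ is convex in $t_1$ on $\{t_1+t_2+t_3\le1\}$.*

*Proof.* Let $\chi\in C_c^\infty((0,1)^3)$ be a probability density. The averages $\int\hat\rho(t+\epsilon z)\chi(z)\,dz$ define smooth elements of $\mathbb K$ that converge uniformly to $\rho$. So we may assume that $\rho$ is smooth.

The operators $Z_j$ commute and preserve smooth functions that are even in each variable. From $Z_j\Delta=(\Delta+2Z_j)Z_j$ we obtain
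$$(Z_i-Z_j)\Delta=(\Delta+2Z_i+2Z_j)(Z_i-Z_j),\qquad Z_1^2\Delta=(\Delta+4Z_1)Z_1^2 .$$
For $i\ne j$, the operator $\Delta+2Z_i+2Z_j$ is the Laplacian of $\mathbb R^7$ when $x_i$ and $x_j$ are read as radii in two copies of $\mathbb R^3$. By (b), the functions $(Z_1-Z_2)V$ and $(Z_2-Z_3)V$ thus lift to superharmonic functions. They vanish at infinity, so they are nonnegative. This is (b) for $V$.

Likewise, $\Delta+4Z_1$ is the Laplacian in $X=(\xi,x_2,x_3)\in\mathbb R^5\times\mathbb R^2$, with $x_1=|\xi|$. Hence
$$Z_1^2V=\Gamma_7*Z_1^2\rho,\qquad\Gamma_7(X)=\frac{3}{16\pi^3|X|^5}.$$
Here $Z_1^2\rho\ge0$. Two integrations by parts give $\int_0^\infty x_1^4Z_1^2\rho\,dx_1=3\int_0^\infty\rho\,dx_1$, so that $\int_{\mathbb R^7}Z_1^2\rho=16\pi^3M(\rho)$. Therefore
$$4\hat V_{t_1t_1}=Z_1^2V\ge3M(\rho)(1+|x|)^{-5},$$
which proves the remaining claims. ∎

For $\rho\in\mathbb K\setminus\{0\}$ and $s\in[0,1]$, let $g=-\partial_1V(e)>0$ and define
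$$u=u[\rho,s]=V-V(e)+sg\,(Q-\tfrac12).$$
Then $u(e)=0$ and $\nabla u(e)=-(1-s)ge$.

**Lemma 6.2.** *The function $u$ is admissible, and $\max_{\overline B}u=u(0)$. With $M=M(\rho)$,*
$$u\le sg(Q-\tfrac12)\le0\ \text{ on }\partial B,\qquad u(x_1,0,0)\ge\kappa M(1-x_1^2)^2\ \text{ for }|x_1|\le1, \tag{6.1}$$
$$x_j\partial_ju\le-2\kappa M(1-|x|^2)\,x_j^2\quad\text{on }B\cap\{u\ge0\},\quad j=1,2,3. \tag{6.2}$$

*Proof.* Admissibility follows from Lemma 6.1. The first bound in (6.1) holds because $V\le V(e)$ on $\partial B$.

The function $\hat u(t_1,0,0)$ vanishes at $t_1=1$ and has nonpositive derivative there. By Lemma 6.1, it is decreasing on $[0,1]$ and at least $\kappa M(1-t_1)^2$. This gives the second bound. Since $u(x)\le u(|x|e)$, it also locates the maximum.

Let $x\in B$ have nonzero coordinates, and put $l=1-|x|^2$. Then
$$0\ge\hat u(t_1+l,t_2,t_3)\ge u(x)+\tfrac l2Z_1u(x)+\kappa Ml^2.$$
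Since $Z_ju\le Z_1u$, we get $x_j\partial_ju\le-2x_j^2(u/l+\kappa Ml)$. This extends to all of $B$ by continuity and implies (6.2). ∎

### 6.2. The nonlinear map

The set $\mathbb K_\alpha=\{\rho\in\mathbb K:\rho(0)=f(\alpha)\}$ is nonempty, convex, closed and bounded in the uniform norm. Let $\rho_*=\frac{15}2(1-|x|^2)_+$, an element of $\mathbb K$ with mass $1$. For $0<\varepsilon\le1$, $\rho\in\mathbb K_\alpha$ and $s\in[0,1]$, define
$$\tilde\rho=\rho+(\varepsilon-M(\rho))_+\,\rho_*,\qquad u=u[\tilde\rho,s],\qquad R^2=\frac\alpha{u(0)},\qquad\mathbf S_\varepsilon(\rho,s)=f(R^2u)\mathbf 1_B .$$

This map takes values in $\mathbb K_\alpha$. Its value is a continuous function by (6.1). Property (b) is preserved because $f$ is monotone and the directions in (b) keep $|x|$ fixed. For (a), note that $f(R^2\hat u)$ is convex and nonnegative in $t_1$ and vanishes at $t_1=1-t_2-t_3$. Its extension by zero is therefore convex.

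Since $u(0)\ge\kappa\varepsilon$, the map $\mathbf S_\varepsilon$ is continuous. Its values are uniformly Lipschitz, so its image is relatively compact.

It remains to show that the added mass is absent at fixed points when $\varepsilon$ is small. The main obstruction would be a star drawn out into a thin filament. The next lemma excludes this. It reflects the gravitational instability of a long cylinder.

**Lemma 6.3.** *Let $\rho=\mathbf S_\varepsilon(\rho,s)$. Put $q=R^2f'(R^2u)$ on $\{\rho>0\}$ and $q=0$ elsewhere. Suppose that $q\ge q_0>0$ on $\{|x_1|\le\ell,\ x_2^2+x_3^2\le b^2\}$, where $\ell\ge2b$. Then $q_0b^2\log(\ell/b)\le C$ for an absolute constant $C$.*

*Proof.* Apply the smoothing in Lemma 6.1 to $\tilde\rho$ and pass to a weak limit. We obtain a nonzero finite measure $\nu\ge0$ on $\mathbb R^7$ and a positive superharmonic function $w=\Gamma_7*\nu$. Away from $\{\xi=0\}$ they satisfy $\nu=Z_1^2\tilde\rho$ and $w=Z_1^2u$ as distributions.

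Since $\tilde\rho$ is Lipschitz, $u$ is $C^2$. On the open set $\{\rho>0,\ \xi\ne0\}$, the convexity of $f$ gives $Z_1^2\tilde\rho\ge Z_1^2\rho\ge qZ_1^2u$. Elsewhere $\nu\ge0$, and $\{\xi=0\}$ has Lebesgue measure zero. Thus $\nu\ge qw\,dX$ on $\mathbb R^7$.

Let $E=\{|\xi|<\ell,\ x_2^2+x_3^2<b^2\}$ and $w_0=\inf_Ew\in(0,\infty)$. For $|\xi|<\ell$ and $b\le r\le\ell$, a fixed fraction of the sphere of radius $r$ about $\xi$ lies in $\{|\xi'|<\ell\}$. Hence, for $X\in E$,
$$w(X)\ge q_0w_0\int_E\Gamma_7(X-X')\,dX'\ge C^{-1}q_0w_0b^2\int_b^\ell\frac{dr}r .$$
Taking the infimum over $E$ proves the lemma. ∎

We also need a symmetry result, whose proof is given in Appendix B.

**Lemma 6.4.** *A bounded admissible $C^2$ solution of $-\Delta W=f(W)$ on $\mathbb R^3$ with $W(0)>0$ is radial.*

**Proposition 6.5.** *For small $\varepsilon$, every fixed point $\rho=\mathbf S_\varepsilon(\rho,s)$, $s\in[0,1]$, has $M(\rho)>\varepsilon$.*

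*Proof.* Otherwise there are $\varepsilon_j\to0$ and fixed points with $M(\tilde\rho_j)=\varepsilon_j$. The $\tilde\rho_j$ are uniformly bounded, so their potentials tend to zero in $C^1$. Hence $g_j\to0$ and $R_j\to\infty$.

The admissible functions $U_j(y)=R_j^2u_j(y/R_j)$ satisfy, in $B_{R_j}$,
$$-\Delta U_j=f(U_j)+o(1),\qquad U_j\le U_j(0)=\alpha,\qquad U_j(y_1,0,0)\ge0 .$$
The functions $\alpha-U_j$ are nonnegative and have bounded Laplacian. By Harnack's inequality and interior estimates, a subsequence of $U_j$ converges in $C^1_{\rm loc}$. The limit is an admissible solution $U\le\alpha$ of $-\Delta U=f(U)$, with $U(0)=\alpha$ and $U\ge0$ on the $y_1$-axis.

As $|y_1|\to\infty$, $U$ decreases to a function $U_\infty(y_2,y_3)$. Harnack's inequality, centered at points of the axis, shows that $U_\infty$ is locally bounded. It solves the same equation in $\mathbb R^2$, and its maximum is $m=U_\infty(0)\ge0$.

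Suppose $m>0$. Then $U\ge U_\infty>m/2$ on an infinite cylinder of some radius $b>0$. For each $\ell$ and all large $j$, we have $U_j>m/4$ on the part of this cylinder where $|y_1|\le\ell$. Lemma 6.3, applied with $\ell/R_j$ and $b/R_j$, gives
$$f'(m/4)\,b^2\log(\ell/b)\le C .$$
This fails for large $\ell$, since $f'(m/4)>0$.

Hence $m=0$. Then $U_\infty$ is harmonic and attains its maximum, so it vanishes identically. Thus $0\le U\le\alpha$, and Lemma 6.4 gives $U=U_\alpha$. But $U_\alpha$ is strictly decreasing in the radius, so it becomes negative by (H2). This is a contradiction. ∎

### 6.3. Existence and shape of the equilibria

*Proof of Theorem 2.4.* We use Browder's theorem [4], the parametric form of Schauder's theorem. It states that if $\mathcal C$ is a nonempty closed convex subset of a Banach space, and $\mathbf S:\mathcal C\times[0,1]\to\mathcal C$ is continuous with relatively compact image, then $\{(\rho,s):\mathbf S(\rho,s)=\rho\}$ has a compact connected subset meeting both $s=0$ and $s=1$.

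Apply it to $\mathbf S_\varepsilon$, with $\varepsilon$ as in Proposition 6.5. At each fixed point $\tilde\rho=\rho$. The density $\rho(\cdot/R)$ has potential $R^2V[\rho](\cdot/R)$, and
$$R^2u(\cdot/R)=R^2V[\rho](\cdot/R)+sgQ+\text{const}.$$
By (2.1), $\rho(\cdot/R)$ solves (1.3) with $\lambda=sg$, and its force ratio is $s$. The triple $(\rho(\cdot/R),\lambda,R)$ depends continuously on $(\rho,s)$. It remains to describe $D=B\cap\{u>0\}$.

If $s=0$, then $u$ is bounded, and $u\le0$ outside $B$. Lemma 6.4 gives $R^2u(\cdot/R)=U_\alpha$.

Let $s>0$. By (6.1), $\overline D\cap\partial B=\{\pm e\}$. By (6.2), $D$ is star-shaped and $\partial D\cap B$ is a regular level surface of $u\in C^2$.

If $s<1$, then $\partial_1u(e)<0$. Since $u\le0$ on $\partial B$, the sets $D$ and $\{u>0\}$ agree near $\pm e$. So $\partial D$ is $C^2$ there as well.

If $s=1$, then $\nabla u(e)=0$, and $\nabla^2u(e)$ is diagonal by evenness. The two bounds in (6.1) give
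$$\partial_1^2u(e)\ge8\kappa M>0,\qquad\partial_j^2u(e)\le-g(1-k_j)<0\quad(j=2,3).$$
As in Section 5, $D$ coincides near $e$ with $\{u>0,\ x_1<1\}$. Thus $D$ fills its Roche lobe at $e$, and by symmetry at $-e$. ∎

## Appendix A. Proof of Lemma 4.3

(1) We first recall a bound from [1]. On $(0,\xi_n)$, set $E=r^3\theta^{n+1}+3r^2\theta\theta'+3r^3\theta'^2$. Direct computation gives
$$E'=(n-5)r^3\theta^n\theta'\ge0,\qquad\Big(\frac{-\theta'}{r\theta^3}\Big)'=\frac E{(r\theta)^4}\ge0 .$$
Hence $-\theta'/(r\theta^3)\ge1/3$, which integrates to $\theta\le(1+r^2/3)^{-1/2}$.

By continuous dependence, $\theta\to(1+r^2/3)^{-1/2}$ locally uniformly as $n\to5$. So $\xi_n\to\infty$, and $M\to\sqrt3$ by dominated convergence. Since $V[\rho](0)=1+M/\xi_n$, we also have $\sigma\to\sqrt3$. Consequently
$$\sigma^3\rho/M\le(3+o(1))(1+r^2/\sigma^2)^{-n/2}.$$
The gradient bound follows from $|\theta'|\le\min\{r/3,\,M/r^2\}$.

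(2) Put $q=n\theta_+^{n-1}$ and $b=\partial_1V[\eta](0)$. Multiply the equation by $\partial_1\theta=V[\partial_1\rho]$ and integrate. Since $q\,\partial_1\theta=\partial_1\rho$, we obtain $b\int\rho=0$. So $b=0$.

Expand $\eta$ in spherical harmonics. A coefficient $\eta_l(r)$ of degree $l\ge1$ solves $\eta_l=qG_l\eta_l$. Here $G_l$ is the symmetric operator with kernel
$$\frac1{2l+1}\,\frac{\min(r,r')^l}{\max(r,r')^{l+1}}$$
with respect to the measure $r^2dr$. Moreover, $|\theta'|=G_1(q|\theta'|)$. Integrating against that measure, we find
$$\int|\eta_l||\theta'|\le\int q|\theta'|\,G_l|\eta_l|\le\int q|\theta'|\,G_1|\eta_l|=\int|\eta_l||\theta'| .$$

For $l\ge2$, the second inequality is strict unless $\eta_l=0$. For $l=1$, equality forces every solution to have one sign, so the solution space is spanned by $\rho'$. By evenness, the degree-one part of $\eta$ is $k\,\partial_1\rho$ for some $k$. Then $0=b=-k\rho(0)/3$, so $k=0$.

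Thus $\eta$ is radial, and $w=V[\eta]$ is a regular radial solution of $-\Delta w=qw+t\rho$. Every such solution has the form
$$w=k'\Big(r\theta'+\frac{2\theta}{n-1}\Big)-\frac{t\,\theta}{n-1}.$$
Since $\int\eta=0$, we have $w(\xi_n)=w'(\xi_n)=0$. The first condition gives $k'=0$, and the second gives $t=0$. Hence $\eta=0$. ∎

## Appendix B. Proof of Lemma 6.4

We compare two solutions of the linearized equation, in the spirit of [2]. Subscripts denote derivatives.

The function $W$ lies in $W^{3,p}_{\rm loc}$ for all $p<\infty$, and it is nonincreasing in each $|x_j|$. Put $q=f'(W)\mathbf 1_{\{W>0\}}\ge0$. Both $W_1$ and $\psi=x_2W_1-x_1W_2$ solve $-\Delta v=qv$.

The function $-W_1$ is nonnegative and superharmonic in $\{x_1>0\}$. If it vanished identically, $W$ would be a nonconstant bounded superharmonic function on $\mathbb R^2$, which is impossible. So $W_1<0$ for $x_1>0$.

By (b), $\psi\ge0$ in $\Lambda=\{x_1,x_2>0\}$, and $\psi=0$ on $\partial\Lambda$. Suppose $\psi\not\equiv0$. Then Hopf's lemma gives $\psi_2>0$ on the face $F=\{x_1>0,\ x_2=0\}$.

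Let $\zeta=\zeta_0(|x|/\ell)$, where $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The field $J=W_1\nabla\psi-\psi\nabla W_1$ is divergence-free and vanishes on $\{x_1=0\}$. Hence
$$I_\ell:=\int_F\zeta\,|W_1|\,\psi_2=\int_\Lambda J\cdot\nabla\zeta .$$
The components of $J$ can be written as
$$J^i=W_1(\delta_{i2}W_1-\delta_{i1}W_2)-x_1\big[\partial_2(W_1W_i)-\partial_1(W_2W_i)\big].$$
Integrating the bracket by parts, we obtain
$$I_\ell\le\int_Fx_1W_1\,\nabla W\cdot\nabla\zeta+\frac C\ell\int_{B_{2\ell}}|\nabla W|^2\le\frac C\ell\int_{B_{2\ell}}|\nabla W|^2, \tag{B.1}$$
because $x_1W_1\le0$ and $\nabla W\cdot\nabla\zeta\ge0$.

Let $v=W-\inf W$. The average of $v$ over any ball is at most its value at the center, and $\inf v=0$. It follows that $\int_{B_r}v=o(r^3)$ as $r\to\infty$. With $\chi=\zeta_0(|x|/(2\ell))$, and using $-\Delta v\ge0$, we find
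$$\int\chi|\nabla v|^2=\frac12\int v^2\Delta\chi+\int\chi v(-\Delta v)\le\frac32\|v\|_{L^\infty}\int v\,|\Delta\chi|=o(\ell).$$
By (B.1), $I_\ell\to0$. But $I_\ell$ is positive and nondecreasing in $\ell$. This contradiction shows that $\psi\equiv0$.

The same argument applies to the pair $(x_2,x_3)$. So $W$ is invariant under rotations about two different axes, and is therefore radial. ∎
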